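# A two-dimensional singular set for the supercritical surface quasigeostrophic equation with a smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $0<\alpha<\frac12$ we construct a smooth solution of the surface quasigeostrophic equation with dissipation $(-\Delta)^\alpha$ and a spacetime smooth force which, at its first singular time, blows up on a set of Hausdorff dimension $2$. Every Sobolev norm of positive order becomes unbounded near each point of this set. The dimension bound of Colombo and Haffter tends to $2$ as $\alpha\to\frac12$. No estimate that allows smooth forces can therefore improve this limit.

## 1. Introduction

Fix $\alpha\in(0,\frac12)$. The forced surface quasigeostrophic (SQG) equation on $\mathbb R^2$ is
$$\mathcal E(\theta):=\partial_t\theta+u\cdot\nabla\theta+(-\Delta)^\alpha\theta=f,\qquad u=\nabla^\perp(-\Delta)^{-1/2}\theta .\tag{1.1}$$
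At the critical order $\alpha=\frac12$, smooth data produce global smooth solutions [KNV, CV]; see [CTV] for the forced case. Below it, smoothness is known under a Hölder bound with exponent larger than $1-2\alpha$ [CW].

Colombo and Haffter developed a partial regularity theory for (1.1) modelled on that of Caffarelli, Kohn and Nirenberg [CKN]. For $f=0$ and $\alpha>1/\sqrt6$, they proved in [CH2] that suitable Leray–Hopf solutions satisfy
$$\dim_{\mathcal H}\operatorname{Sing}\theta\le \frac1{2\alpha^2}.$$
This improves [CH1], where $\frac{4-4\alpha}{2\alpha}$ is proposed as the optimal bound. Both numbers tend to $2$ as $\alpha\to\frac12$, although the singular set is empty in the limit. In [CH1] this discrepancy is traced to the covering argument. We show that, in the presence of a smooth force, it is a property of the equation.

**Theorem 1.1.** *Let $\alpha\in(0,\frac12)$. There are $t_\infty>0$, a datum $\theta_0\in C_c^\infty(\mathbb R^2)$, a force $f\in C^\infty([0,\infty);H^\infty)$ vanishing for $t\ge t_\infty$, and a compact set $E\subset\mathbb R^2$ with*
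$$\dim_{\mathcal H}E=2,$$
*such that (1.1) has a solution $\theta\in C^\infty([0,t_\infty);H^\infty)$ with $\theta(0)=\theta_0$ and*
$$\limsup_{t\uparrow t_\infty}\|\theta(t)\|_{H^\sigma(B)}=\infty$$
*for every $\sigma>0$ and every open ball $B$ meeting $E$. The force can be taken arbitrarily small in any prescribed $H^k(\mathbb R^2\times(0,\infty))$.*

By weak–strong uniqueness, every Leray–Hopf solution with these data agrees with $\theta$ before $t_\infty$. Its singular set thus contains $E\times\{t_\infty\}$. In particular, no dimension bound below $2$ holds for smooth forces, for any supercritical $\alpha$, and no nontrivial bound holds on the time slice of first blow-up. The solution stays bounded by the maximum principle, yet it loses all Sobolev regularity.

The theorem has two limitations. It uses the force, and so does not decide global regularity for $f=0$, the case for which [CH1, CH2] are stated. For fixed $\alpha$, it also leaves a gap between $2$ and their upper bounds.

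For Navier–Stokes, Scheffer [Sch] showed that the bound of [CKN] is sharp for the Navier–Stokes *inequality*; see also [Oz]. Theorem 1.1 is a counterpart for an actual equation.

Our construction belongs to the layer cascades introduced by Córdoba and Martínez-Zoroa [CM1]. Combining amplification with corrections of arbitrarily high order to obtain a smooth force is an idea of [CM2, ABC]. We treat phases as independent variables, as in geometric optics and in [Zh]. Other recent blow-up results include [OAI] for forced Navier–Stokes and [CDLM] for generalized SQG in the Sobolev well-posedness regime. According to [Sad], Silvestre has recently obtained singularities of smooth SQG solutions on the torus; we have not seen that work. We know of no earlier lower bound on the dimension of the singular set of (1.1).

The main new ingredient is an amplifier that loses almost no amplitude and almost no area. Short waves in SQG are not amplified at leading order, so we work at the wavelength of the previous layer. The amplifier uses the neutral modes of a sinusoidal flow, whose instability goes back to [MS] (see [FS] for SQG). It is a quasimode of the type found in [DSZ], and we estimate it with vector fields adapted to the shear, as in [CZ].

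## 2. Strategy of the proof

### 2.1. The mechanism

The solution consists of nearly parallel waves with frequencies $\lambda_{j+1}=\lambda_j^{1+\delta}$. On small patches, the finest wave is close to the one-dimensional profile
$$\cos y+b\cos\big((2+\tfrac1M)y\big).$$
One step has two stages.

- *Emission.* The weak second wave creates adjacent zones of gain and loss for transversal perturbations. A negligible force then produces a pulse, which leaves a transversal wave near the zeros of the velocity.
- *Shearing.* The profile shears this wave up to the next frequency, with essentially no change in amplitude. Two pulses, with wavenumbers in the ratio $2+1/M'$, reproduce the profile.

Each step loses only a power of $M$ in amplitude and area, and we can take $M=\lambda_j^{o(1)}$.

### 2.2. Parameters and states

Let $C_*$ be a large absolute constant and let $\delta>0$ be small; both are fixed in Section 3.1. Given $\lambda_0,m\ge1$ and an integer $M$, put
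$$\lambda_j=\lambda_0^{(1+\delta)^j},\quad R=\lambda_0^\delta,\quad b=M^{-3/5},\quad \varepsilon=M^{-C_*},\quad \hat m=m\varepsilon^{-2},\quad m'=m\varepsilon^{-4}.$$
For $\nu\in\mathbb Z^2$ write $\langle\nu\rangle_M=\nu_1M+\nu_2(2M+1)$, and let $\mathbf e_1,\mathbf e_2$ be the standard basis.

Let $z=(x,\varphi_1)\in\mathbb R^2\times\mathbb T$, with distance $\lambda_0|dx|+|d\varphi_1|$. The norm $\|F\|_J$ is the largest supremum norm of a derivative of $F$ of order at most $J$ in the fields $(\lambda_0m)^{-1}\partial_x$ and $m^{-1}\partial_{\varphi_1}$.

**Definition 2.1.** A *state* of order $J$ and degree $d$, with parameters $(\lambda_0,M,m)$, consists of:

- a number $a\in[1/m,1]$ and compact sets $\Sigma_1\subset\{|x|\le2-1/\lambda_0\}$, $\Sigma_2\subset\Sigma_1\times\mathbb T$;
- smooth real phases $\Phi_1(x)$, $\Phi_2(z)$ on the $1/m$-neighbourhoods of $\Sigma_1$, $\Sigma_2$;
- smooth real profiles $\vartheta_0(x)$, $\vartheta_1(z)$, $\vartheta_2(z,\varphi_2)$;
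- finitely many *boxes* $Q\times I_Q\subset\Sigma_2$, where the $Q$ are closed squares of side $1/(\lambda_0m)$ with disjoint interiors and $|I_Q|=1/m$.

We require the following.

**(S1)** $\vartheta_1$ has zero mean in $\varphi_1$ and vanishes for $x\notin\Sigma_1$. Moreover $\|\vartheta_0\|_J,\|\vartheta_1\|_J\le m$. For $\vartheta_0$ this also holds with $L^2$ in place of $L^\infty$.

**(S2)** $\vartheta_2=\operatorname{Re}\sum A_\nu(z)e^{i\langle\nu\rangle_M\varphi_2}$, summed over $|\nu|\le d$ with $\langle\nu\rangle_M>0$. The $A_\nu$ are supported in $\Sigma_2$ and $\|A_\nu\|_J\le M^2a$.

**(S3)** With $\xi_1=\nabla\Phi_1$ and $\xi_2=\nabla_x\Phi_2+\partial_{\varphi_1}\Phi_2\,\xi_1$,
$$\|\xi_1\|_J\le2\lambda_1,\quad|\xi_1|\ge\lambda_1M^{-3},\quad\|\xi_2\|_J\le\lambda_2,\quad|\xi_2|\ge\lambda_2M^{-2},$$
$$\|\nabla_x\Phi_2\|_J\le\lambda_1R^{7\delta},\qquad\|\partial_{\varphi_1}\Phi_2\|_J\le R^{1+7\delta}.$$

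**(S4)** On the boxes, $M|\xi_2|\in[\lambda_2,2\lambda_2]$, $|A_{\mathbf e_1}|\in[a,2a]$, $|A_{\mathbf e_2}|\in[ab,2ab]$, and $|A_\nu|\le\varepsilon a$ for all other $\nu$.

The *realization* of a state is the function of $x$ obtained from $\vartheta_0+\vartheta_1+\vartheta_2$ by substituting $\varphi_1=\Phi_1(x)$ and $\varphi_2=\Phi_2(x,\varphi_1)$.

### 2.3. The inductive step

**Proposition 2.2.** *For every $N$ there are $J(N)$ and $d(N)$, nondecreasing in $N$, with the following property. Given $d$ and $J'$, let $M$ be sufficiently large in terms of $N,d,J'$, and let $M'$ be an integer. Assume*
$$M\le M'\le M^{1.1},\qquad m'\le R^\delta,\qquad\lambda_0\le M^N.\tag{2.1}$$
*Take a state of order $J(N)$ and degree $d$, and set $\tau=4\lambda_3/(a\lambda_2^2)$. Then there are $\theta\in C^\infty([0,2\tau];H^\infty)$ and a new state of order $J'$ and degree $d(N)$, with parameters $(\lambda_1,M',m')$, such that:*

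1. *At all times, $\|\mathcal E(\theta)\|_2\le\lambda_0^{-N}$, $\|\nabla\theta\|_\infty\le\lambda_0^2$, and $\|\partial^\gamma_{x,t}\theta\|_2\le\lambda_0^{3+3|\gamma|}$ for $|\gamma|\le N$.*
2. *$\theta(0)$ is within $\lambda_0^{-N}$ in $L^2$ of the old realization, and has compact support if $\vartheta_0=0$. The function $\theta(\tau)$ is the new realization.*
3. *Each old square contains exactly $\lceil R^2/m'\rceil$ new squares, and there are no other new squares.*

Sections 3–6 prove this proposition. Section 7 deduces Theorem 1.1.

## 3. Preliminary definitions and results

### 3.1. Notation

Implicit constants may depend on $N,d,J'$, on the lengths of finite expansions, and on the number of derivatives taken. They do not depend on $M$, $\lambda_0$ or the state. *Exponents* denoted by $C$ are absolute, and in particular independent of $C_*$ and $\delta$.

We choose $C_*$ so that each factor $M^C$ below is at most $\varepsilon^{-1/10}$. We then choose $\delta<1/100$ so that $2\alpha(1+\delta)^3\le1$ and each factor $R^{C\delta}$ below is at most $R^{1/6}$. Note that $R^{-1/3}\le\varepsilon^{10}$.

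A quantity is *negligible* if it is $O(\lambda_0^{-L})$, where $L$ can be made as large as we wish by increasing $J$ and the lengths of the expansions. Since $\lambda_0\le M^N$, it suffices to gain arbitrarily many powers of $M$. All these lengths are fixed at the end in terms of $N$ alone.

We write $F=O(A)$ if $F$ and all its derivatives in the *normalized fields*
$$(\lambda_0\hat m)^{-1}\partial_x,\qquad\hat m^{-1}\partial_{\varphi_1}$$
are bounded by constants times $A$. Each stage will add fields for the remaining variables. For $\vartheta_0$, its increments and its velocity we require these bounds in $L^2$ as well. On such functions the Riesz transforms cost $\log\lambda_0$, and $(-\Delta)^\alpha$ costs $(\lambda_0\hat m)^{2\alpha}$.

Finally, $O_*(A)$ means $O(R^{C\delta}A)$. Thus $a$, $M$, $m'$, $\lambda_{j+1}/(R\lambda_j)$ for $j\le2$, and their inverses are $O_*(1)$.

### 3.2. Mollification and patches

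We convolve $\vartheta_0,\vartheta_1,A_\nu,\Phi_1,\Phi_2$ in $z$ at scale $1/\hat m$. We use a compactly supported kernel of mass one whose moments of orders $1,\dots,J$ vanish, and we enlarge the $\Sigma_j$ accordingly.

If $\|F\|_J\le A$, the normalized derivatives of order $j$ of its mollification are $O(\varepsilon^{2\min(j,J)}A)$. Up to order $J$, they differ from those of $F$ by at most a constant times $\varepsilon^{2J}A$. By the Leibniz rule, mollification therefore commutes with the product defining $\xi_2$ up to a negligible error.

Hence the realization changes negligibly, and the upper bounds in (S1)–(S3) become $O$-bounds of all orders. The normalized derivatives of $\xi_j$ are $O(\varepsilon)|\xi_j|$, so smooth homogeneous functions of $\xi_j$ obey the bounds given by their degree.

To each box we associate the concentric *patch* with sides $1/(\lambda_0\hat m)$ and $1/\hat m$. Evaluating the original state at its centre, set
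$$a_*=|A_{\mathbf e_1}|,\quad b_*=|A_{\mathbf e_2}|/a_*,\quad\lambda_*=M|\xi_2|,\quad\mathbf n=\xi_2/|\xi_2|.$$
On the patch,
$$\vartheta_2=a_*(\Theta+O(\varepsilon)),\qquad M\xi_2=\lambda_*(\mathbf n+O(\varepsilon)),\qquad\Theta=\cos y+b_*\cos(2y+X/M).\tag{3.1}$$
Here $y$ and $X$ both equal $M\varphi_2$ up to additive constants, and $b_*\in[b/2,2b]$.

### 3.3. Multipliers on oscillating functions

**Lemma 3.1.** *Let $\kappa\in\{-1,2\alpha\}$ and $\Xi\ge1$. Let $A$ be supported in $\{|x|\le3\}$, and let $\Phi$ be real on the $1/\Xi$-neighbourhood of its support. Assume*
$$|\partial^\gamma A|\lesssim\Xi^{|\gamma|},\qquad|\partial^\gamma\nabla\Phi|\lesssim\Xi^{|\gamma|}|\nabla\Phi|,\qquad M\Xi\le|\nabla\Phi|\le\lambda_0^C .$$
*Then*
$$|D|^\kappa(Ae^{i\Phi})=e^{i\Phi}\sum_{j<L}\mathcal P_jA+r_L .$$
*The $L^2$ norm of $r_L$ (of $\nabla r_L$ if $\kappa=-1$) is $\lesssim\lambda_0^CM^{-L}$. We have $\mathcal P_0A=|\nabla\Phi|^\kappa A$. In general $\mathcal P_jA$ is a universal expression, linear in $A$ and homogeneous of degree $\kappa-j$ in $\Phi$. It involves smooth functions of $\nabla\Phi$ and a total of $j$ derivatives falling on $A$ and $\nabla\Phi$.*

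*Proof.* Use a partition of unity at scale $c/\Xi$ and rescale. Frequencies much smaller than $|\nabla\Phi|$ contribute a negligible amount by non-stationary phase. On the others the symbol is smooth, and the statement is the stationary phase expansion of a pseudodifferential operator applied to $Ae^{i\Phi}$ [Ta, Ch. VIII, §7], with small parameter $\Xi/|\nabla\Phi|\le1/M$. The number of pieces is polynomial in $\lambda_0$. ∎

### 3.4. The lifted system

Above each patch we introduce a third angle $\varphi_3$, with phase
$$\Phi_3=\zeta\cdot x+S'(z,t)+S''(z,\varphi_2,t),$$
where $\zeta=O(\lambda_2)$ is constant on the patch. Write $\partial_j=\partial_{\varphi_j}$ and define recursively
$$\boldsymbol\nabla=\nabla_x+\sum_j\xi_j\partial_j,\qquad\xi_j=\boldsymbol\nabla\Phi_j.$$

We seek $\vartheta=\sum_{j=0}^3\vartheta_j$, where $\vartheta_j$ depends on $(x,\varphi_1,\dots,\varphi_j,t)$ and has zero mean in $\varphi_j$ for $j\ge1$. For $j\ge1$, define $|\mathbf D|^\kappa\vartheta_j$ by applying the truncated expansion of Lemma 3.1 to each Fourier mode in $\varphi_j$, with derivatives replaced by $\boldsymbol\nabla$. We use $\Xi=\lambda_{j-1}m'$ for $j=1,2$; the case $j=3$ is specified in each stage. Modes of order above $\lambda_0$ are negligible. On $\vartheta_0$ we use the exact operators. Set
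$$\psi_j=|\mathbf D|^{-1}\vartheta_j,\qquad u_j=\boldsymbol\nabla^\perp\psi_j,\qquad V_k=\sum_{i\le k}\Big(u_i\cdot\nabla_x+\sum_{1\le j\le i}(u_i\cdot\xi_j)\partial_j\Big).$$
The lifted system is
$$\partial_t\Phi_j+V_{j-1}\Phi_j=0\quad(j=1,2,3),\qquad\partial_t\vartheta+V_3\vartheta+|\mathbf D|^{2\alpha}\vartheta=0.\tag{3.2}$$
We split the equation for $\Phi_3$ into
$$\partial_tS'+(u_0+u_1)\cdot\zeta+V_1S'=0,\tag{3.3}$$
$$\partial_tS''+u_2\cdot\zeta+V_2S''+(V_2-V_1)S'=0.\tag{3.4}$$

*In the first stage* we instead put $S''=0$, omit (3.4), and add $(u_2\cdot\xi_3)\partial_3$ to $V_3$.

Successive means in $\varphi_3,\varphi_2,\varphi_1$ split the last equation of (3.2) into equations for the four profiles. All operations on $\vartheta_j$, $j\ge1$, are local in the variables preceding $\varphi_j$, so supports in those variables are preserved.

**Lemma 3.2.** *If the lifted system holds up to negligible errors, its realization $\theta$ has negligible $\|\mathcal E(\theta)\|_2$.*

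*Proof.* By induction on $j$, the equation for $\Phi_j$ says that the realized angle $\varphi_j$ is transported by $u_0+\dots+u_{j-1}$. In the first stage, $\varphi_3$ is transported by $u_0+u_1$. The material derivative of $\varphi_j$ along the total velocity is therefore the coefficient of $\partial_j$ in $V_3$. Apply the chain rule and Lemma 3.1. All factors multiplying the errors are polynomially bounded in $\lambda_0$. ∎

### 3.5. Slow terms

The first stage will last for a time $O_*(1/\lambda_2)$. Let $\varsigma=1$ in the first stage and $\varsigma=a\lambda_2t$ in the second. In both cases $\varsigma=O_*(R)$.

**Lemma 3.3.** *Suppose that the profiles are $O_*(1)$, that $\partial_2$ and $\partial_3$ cost a factor $O_*(1)$, and that*
$$\psi_3=O_*\Big(\frac1{\lambda_2\varsigma}\Big),\quad\Phi_j-\Phi_j(0)=O(R^{1/2})\ \ (j=1,2),\quad S'=O(R^{1/2}\varsigma),\quad S''=O_*(\varsigma).$$
*Then the following hold.*

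*(a) $\xi_j=\xi_j(0)+O_*(R^{-1/2}\lambda_j)$ for $j=1,2$, and*
$$\xi_3=\zeta+\partial_2S''\xi_2+O_*(R^{-1/2}\lambda_2\varsigma),\qquad\xi_2\wedge\xi_3=\xi_2\wedge\zeta+O_*(R^{-1/2}\lambda_2^2).$$

*(b) $V_0,V_1,V_2$ and $|\mathbf D|^{2\alpha}$ cost a factor $O_*(\lambda_0)$. Moreover $V_{j-1}\Phi_j=O_*(\lambda_1)$ for $j=1,2$.*

*(c) With $\psi=\psi_2+\psi_3$ in the first stage and $\psi=\psi_3$ in the second,*
$$V_3=(\xi_2\wedge\xi_3)(\partial_2\psi\,\partial_3-\partial_3\psi\,\partial_2)+V',\tag{3.5}$$
*where $V'$ costs a factor $O_*(\lambda_1/\varsigma)$.*

*Proof.* The bounds on the $\xi_j$ follow from their definitions and (S3). The essential point is that
$$\xi_1\wedge\xi_2=\xi_1\wedge\nabla_x\Phi_2=O_*(\lambda_1^2).$$
With $S=S'+S''=O_*(R^{3/2})$, this gives
$$\xi_2\wedge\xi_3=\xi_2\wedge(\zeta+\nabla_xS)-\partial_1S\,\xi_1\wedge\xi_2,$$
$$\xi_1\wedge\xi_3=\xi_1\wedge(\zeta+\nabla_xS)+\partial_2S''\,\xi_1\wedge\xi_2=O_*(\lambda_1\lambda_2).$$
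The first identity completes (a).

Next, $u_i=O_*(1)$, $\psi_i=O_*(1/\lambda_i)$ for $i=1,2$, and
$$u_i\cdot\xi_j=\nabla_x^\perp\psi_i\cdot\xi_j+\sum_{l\le i}\partial_l\psi_i\,\xi_l\wedge\xi_j .$$
For $j\le i$, the first term and the terms with $\{l,j\}=\{1,2\}$ are $O_*(\lambda_0)$. The terms with $\{l,j\}=\{1,3\}$ are $O_*(\lambda_1/\varsigma)$. Those with $\{l,j\}=\{2,3\}$ are displayed in (3.5). The extra first-stage term equals $\partial_2\psi_2\,\xi_2\wedge\xi_3+O_*(\lambda_1)$.

Finally, $\lambda_3^{2\alpha}\le\lambda_0=O_*(\lambda_1/\varsigma)$. The bound on $V_{j-1}\Phi_j$ follows from (S3) and $u_1\cdot\xi_1=O_*(\lambda_0)$. ∎

We collect the unknowns in a vector $v$ with components
$$\frac{\vartheta_j-\vartheta_j(0)}a\ (j\le2),\qquad\frac{\vartheta_3}a,\qquad\frac{\Phi_j-\Phi_j(0)}{R^{1/2}}\ (j=1,2),\qquad\frac{S'}{R^{1/2}\varsigma}.$$
Call a term on the right-hand side of the evolution equations *slow* unless it comes from the displayed term of (3.5) or from $u_2\cdot\zeta$ in (3.4).

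Since $\tau=O_*(1/\lambda_1)$ and $\int dt/\varsigma=O_*(1/\lambda_2)$, the time integrals of the slow terms contribute $O_*(R^{-1/2})$ to $v$. All our expressions are built from products, linear operators and smooth functions of the covectors. Differentiating along a segment therefore gives the same bound for the Lipschitz constants of these contributions in $v$.

### 3.6. Finite iteration and gluing

We will write each stage as $\mathcal Lv=\mathcal N(v)$, with $\mathcal L$ linear. We will have a right inverse $\mathcal R$ and an element $v^\circ=O(\varepsilon)$ of the kernel of $\mathcal L$, both up to negligible errors.

Suppose that $\mathcal R\mathcal N$ preserves the bound $O(\varepsilon)$ and maps differences of size $O(A)$ to differences of size $O(A/M)$. Then
$$v_0=v^\circ,\qquad v_{n+1}=v^\circ+\mathcal R\mathcal N(v_n)\tag{3.6}$$
satisfies $v_{n+1}-v_n=O(M^{-n})$. A fixed iterate thus solves the system up to a negligible error. No convergence is needed. Loss of derivatives is harmless because $O$ controls derivatives of all orders.

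**Lemma 3.4.** *Let $\theta,\theta'$ be defined on a time interval of length $\lambda^{-2}$, with spatial gradients bounded by $\lambda^2$. Suppose that $\mathcal E(\theta)$, $\mathcal E(\theta')$ and the initial value of $\theta-\theta'$ are at most $\epsilon$ in $L^2$. If $\chi(t)$ is a cutoff at scale $\lambda^{-2}$, then*
$$\|\mathcal E(\chi\theta+(1-\chi)\theta')\|_2\le C\lambda^2\epsilon .$$

*Proof.* The $L^2$ energy estimate for $w=\theta-\theta'$ gives $\|w\|_2\le C\epsilon$. The residual equals
$$\chi\mathcal E(\theta)+(1-\chi)\mathcal E(\theta')+\dot\chi w-\chi(1-\chi)\nabla^\perp|D|^{-1}w\cdot\nabla w. \qquad ∎$$

## 4. The linear amplifier

### 4.1. The cell problem

Fix a patch and put
$$\ell=M^{4/5},\qquad T=M^3,\qquad T_1=M^{10}.$$
We now treat $y\in\mathbb T$ and $X\in\mathbb R/2\pi M\mathbb Z$ as independent variables. A prime denotes $\partial_y+\partial_X$. The velocity of $\Theta$, and its deviation from $\Theta'$, are
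$$U=-\sin y-b_*\sin(2y+X/M),\qquad h=\Theta'-U=-(1+\tfrac1M)b_*\sin(2y+X/M).$$

Fix once and for all a finite set of transcendental numbers in $(0,0.46)$ that meets $[0.3/r,0.45/r]$ for every $r\in[1,8]$. Let $k$ belong to this set, and put
$$K_\nu=k\langle\nu\rangle_{M'}/M',\qquad P_\nu=\nu_1p_1+\nu_2p_2,$$
where $p_i\in\frac1M\mathbb Z$ is nearest to $-(1-K_{\mathbf e_i}^2)^{1/2}$.

A *$\nu$-mode* is a function $G(y,X,s)$ that stands for $Ge^{iP_\nu M\varphi_2+i\langle\nu\rangle_{M'}\varphi_3}$. On $\nu$-modes, with $K=K_\nu$ and $P=P_\nu$, define
$$\partial=\partial_y+\partial_X+iP,\qquad D=-i\partial,\qquad\Lambda=(D^2+K^2)^{1/2}.$$
The linearization of inviscid SQG at $\Theta$ is
$$\mathcal L_\nu w=\partial_sw+iKUw-iK\Theta'\Lambda^{-1}w.\tag{4.1}$$
For fixed $\nu\ne0$ we have $M^{-1.1}\lesssim|K|\lesssim1$.

**Lemma 4.1.** *Fix $\nu\ne0$. As $M\to\infty$, the set $P+\mathbb Z$ stays away from the real solutions $\eta$ of $\eta^2+K^2=1$. The only exception is the point $P$ itself when $\nu=\pm\mathbf e_i$. If $\nu_1+2\nu_2=0$, the set also stays away from $0$.*

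*Proof.* Put $r_1=\sqrt{1-k^2}$ and $r_2=\sqrt{1-4k^2}$. In the limit, $K=k(\nu_1+2\nu_2)$ and $P=-\nu_1r_1-\nu_2r_2$. Since $k$ is transcendental, $1,r_1,r_2,r_1r_2$ are linearly independent over $\mathbb Q(k)$.

Thus $(P+j)^2+K^2=1$ with $j\in\mathbb Z$ forces $\nu_1\nu_2=j\nu_1=j\nu_2=0$. Then $j=0$, $\nu=n\mathbf e_i$, and $n^2=1$. The same independence gives $P\notin\mathbb Z$. ∎

When $\nu\neq0$ and $\nu_1+2\nu_2=0$, we multiply all symbols by a fixed cutoff that vanishes near $\eta=0$ and equals $1$ near $P+\mathbb Z$ and at infinity. By Lemma 4.2(c) below, this causes only negligible errors. For $\nu\ne0$, the symbols of $\Lambda$ and $\Lambda^{-1}$ then have bounds uniform in $M$.

### 4.2. A class of functions

Let $\beta_0$ be $1/U'$ times a cutoff in $U$ that equals $1$ for $|U|\le\frac34$ and vanishes for $|U|\ge0.9$. Let $\beta_1$ be a cutoff in $U$ that vanishes for $|U|\le\frac14$ and equals $1$ for $|U|\ge\frac13$. Consider the operators
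$$T_1^{-1}\partial,\qquad\ell(\partial_X-\beta_0U_X\partial),\qquad T^{-1}(\beta_0\partial+iKs),\qquad T^{-1}\beta_1\partial,\qquad T\partial_s.\tag{4.2}$$
If $\nu\neq0$, we add to this list multiplication by
$$\varpi=(M/\ell)(e^{iX/M}-1).$$

In Sections 4 and 5, $G=O(A)$ means that every composition of these operators, applied to $G$, is bounded by a constant times $A$ for $s\le12T_1$. The second operator measures slow modulation while following the zeros of $U$. The third commutes with $\partial_s+iKU$ near those zeros. The weight $\varpi$ localizes nonzero modes to $|X|\lesssim\ell$.

**Lemma 4.2.** *Let $G=O(A)$ be a $\nu$-mode.*

*(a) Its product with a $\nu'$-mode of size $O(A')$ is a $(\nu+\nu')$-mode of size $O(AA')$.*

*(b) If $\mathfrak a$ is a symbol of order $-1$, then $\mathfrak a(D)G=O(A)$. For order at most $1$, the bound is $O(T_1^2A)$.*

*(c) If $\mathfrak a\in C_c^\infty$, then $\mathfrak a(D)G$ obeys the same bounds with $\partial$, $\ell\partial_X$ and $Ks/T$ added to the list. Hence its Fourier components with $X$-frequency above $\ell^{-1/2}$ are negligible. If $\operatorname{supp}\mathfrak a$ misses $P+\mathbb Z$ by a fixed distance, all of $\mathfrak a(D)G$ is negligible.*

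*(d) If $\nu=0$, a symbol homogeneous of degree $\kappa\le1$ and set to $0$ at $\eta=0$ costs at most $M^{C+|\kappa|}$.*

*Proof.* The operators (4.2) obey the Leibniz rule, because $K_\nu$ and $P_\nu$ are additive in $\nu$. If $\nu+\nu'\neq0$, at least one factor carries the weight $\varpi$. This proves (a).

The operator $\mathfrak a(D)$ acts on each line $X-y=\text{const}$ and commutes with $\partial$, $\partial_X$, $\partial_s$ and $s$. The functions $\beta_0$, $\beta_1$, $\ell\beta_0U_X$ and $\ell\partial_X\varpi$ are bounded together with all their derivatives in $\partial_y$ and $\ell\partial_X$.

Every iterated commutator of $\mathfrak a(D)$ with the listed operators is therefore, on each line, a pseudodifferential operator of order $-1$ with uniform bounds. Its kernel is bounded by a constant times
$$\big(1+|\log|y-y'||\big)\langle y-y'\rangle^{-2}.\tag{4.3}$$
This proves (b) for order $-1$. For order at most $1$, factor out $1-\partial^2$.

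In (c) these commutators are smoothing, so factors $\partial$ can be inserted at no cost. The second and third operators in (4.2) then control $\ell\partial_X$ and $Ks/T$. The remaining assertions follow from the bounds on powers of $\ell\partial_X$.

For (d), use (b) on high frequencies. On low frequencies, use the derivatives in (c), which commute with the multiplier. There are $O(M)$ low frequencies $\eta\in\frac1M\mathbb Z$, and the nonzero ones satisfy $|\eta|\ge1/M$. ∎

### 4.3. A right inverse and two pulses

By conjugation it suffices to treat $K>0$.

**Proposition 4.3.** *Fix $\nu\ne0$.*

*(i) There is a linear operator $\mathcal R_\nu$ with the following property. If $F=O(A)$ is supported in $0\le s\le12T_1$, then $w=\mathcal R_\nu F$ is $O(M^CA)$ and vanishes for $s\le0$. Moreover $(\mathcal L_\nu w-F)/A$ is negligible.*

*(ii) For $i=1,2$ there is an $\mathbf e_i$-mode $w_i^\circ=O(T\log M)$, vanishing for $s\le T$, such that $\mathcal L_{\mathbf e_i}w_i^\circ$ is negligible. For $2T\le s\le12T_1$,*
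$$|w_i^\circ|=(c_i+o(1))\,T/\ell\quad\text{on}\quad\Big\{|U|\le\frac1{MT},\ |y|\le1,\ \ell\le X\le\ell+20\Big\}.\tag{4.4}$$
*The numbers $c_i$ lie between two positive constants.*

*Proof.* **Step 1: Laplace transform.** Let $\hat G(\omega)=\int e^{i\omega s}G\,ds$ on the line $\operatorname{Im}\omega=1/T_1$, and set $c=\omega/K$. Then $\partial_s$ becomes $-i\omega$, and $iKs$ becomes $K\partial_\omega$.

Write $\hat O(A)$ for the corresponding class, with supremum norms in $(y,X,\omega)$. Its members decay faster than any power of $T\omega$. Multiplication by $c$ costs $1/(KT)\lesssim M^{-1.9}$. Lemma 4.2 holds for this class with the same proof.

Put $H=\hat F/(iK)=\hat O(M^CA)$. It suffices to solve
$$(\Lambda-1)\psi=\frac{(h+c)\psi+H}{U-c}\tag{4.5}$$
up to a negligible error, and to define
$$\hat w=\frac{\Theta'\psi+H}{U-c}.\tag{4.6}$$
Indeed, $\Lambda\psi-\hat w$ is then negligible, and the transform of $\mathcal L_\nu w-F$ is $iK\Theta'(\psi-\Lambda^{-1}\hat w)$.

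**Step 2: the singular factor.** Apply to $U-c$ a nonempty composition of the first four operators in (4.2), regarding it as a coefficient, so that $P=0$. There are two cases.

- If the innermost operator is the first one, the result is $O(1/T_1)$, while $|U-c|\ge\operatorname{Im}c\gtrsim1/T_1$.
- Otherwise the result is bounded and vanishes for $|U|\le\frac14$.

For $|c|\le\frac18$, the result is therefore $O(|U-c|)$. So all derivatives of $(U-c)^{-1}$ in these fields are bounded by constants times $|U-c|^{-1}$.

For $|c|$ bounded away from $0$, we have $|T\omega|\gtrsim M^{1.9}$. Any loss of powers of $T_1$ is then absorbed by the decay in $T\omega$.

The zeros of $U$ on each line are simple and uniformly separated. Combining these facts with (4.3), we get
$$H=\hat O(A)\quad\Longrightarrow\quad\mathfrak a(D)\frac H{U-c}=\hat O(A\log^2M)\tag{4.7}$$
for symbols of order $-1$. Integrating in $\omega$ instead shows that the inverse transform of $H/(U-c)$ is $O(A\log M)$.

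Let $\chi_0\in C_c^\infty$ equal $1$ near the zeros of the symbol $\sqrt{\eta^2+K^2}-1$, and also near $0$ if $\nu_1+2\nu_2=0$. By Lemma 4.1, we can arrange that its support avoids $P+\mathbb Z$, except for the point $P$ when $\nu=\mathbf e_i$. Set
$$\mathcal A=(1-\chi_0(D))(\Lambda-1)^{-1},\qquad\mathcal Q=\frac{h+c}{U-c}.$$
The operator $\mathcal A$ has order $-1$. By (4.7), $\mathcal A\mathcal Q$ costs $b\log^2M$.

**Step 3: non-resonant modes.** If $\nu\ne\mathbf e_1,\mathbf e_2$, Lemma 4.2(c) shows that $\mathcal A$ inverts $\Lambda-1$ up to negligible errors. The finite sum
$$\psi=\sum_{j<L}(\mathcal A\mathcal Q)^j\mathcal A\frac H{U-c}$$
solves (4.5) with the required accuracy.

**Step 4: resonant modes.** Let $\nu=\mathbf e_i$ and $p=p_i<0$. Write $\bar q$ for the mean in $y$ of $\chi_0(D)q$. By Lemma 4.2(c),
$$(\Lambda-1)\mathcal Aq=q-\bar q$$
up to a negligible error, for each function $q$ used below.

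Let $Y(X,\omega)=\hat O(A)$, with the additional bounds of Lemma 4.2(c). We claim that
$$(\Lambda-1)Y-\overline{\mathcal QY}=\mathcal MY+\hat O(A/M),\qquad\mathcal M=i\big(|p|\partial_X+b_*\sin(X/M)\big).\tag{4.8}$$
Taylor expansion of the symbol at $p$ gives $(\Lambda-1)Y=-ip\,\partial_XY+\hat O(A/M)$, since $\ell^{-2}\le1/M$.

For the second term, let $\langle\cdot\rangle$ denote the mean in $y$. The function $U$ is analytic in $y$ and has simple zeros. Deforming the contour shows that $\langle h/(U-c)\rangle$ and $\langle1/(U-c)\rangle$ extend smoothly to small $c$ from the upper half-plane. They are also smooth in $b_*$ and $X/M$.

Now $\sin(2y+X/M)$ is $\pi$-periodic in $y$, whereas $\sin y$ changes sign under $y\mapsto y+\pi$. The principal value in the next formula therefore vanishes, and Plemelj's formula gives
$$\Big\langle\frac{-\sin(2y+X/M)}{-\sin y-i0}\Big\rangle=-i\sin(X/M).$$
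Thus $\langle\mathcal Q\rangle=-ib_*\sin(X/M)+O(b^2+b/M+|c|)$, with corresponding bounds for derivatives. Larger values of $c$ are absorbed as in Step 2. Since $\overline{\mathcal QY}=\langle\mathcal Q\rangle Y$ up to a negligible error, (4.8) follows.

The kernel of $\mathcal M$ contains
$$Y_0(X)=\exp\big(b_*M(\cos(X/M)-1)/|p|\big),$$
which has Gaussian decay at scale $\ell=(M/b)^{1/2}$. For $|X|\le M$, define
$$\mathcal G\bar q(X)=\frac1{i|p|}\int_0^X\frac{Y_0(X)}{Y_0(X')}\,\bar q(X')\,dX',$$
and cut this function off at $|X|\sim M$. The kernel is bounded by $\exp(-c_0(X^2-X'^2)/\ell^2)$ for some $c_0>0$. Hence $\mathcal G$ preserves the weights $\varpi^j$ at a cost $\ell$.

The differential equation gives the bounds for $\ell\partial_X$, because $\ell b_*|\sin(X/M)|\lesssim|\varpi|$. The cutoff error is negligible by the weights. So $\mathcal G$ is a right inverse of $\mathcal M$, up to negligible errors, with cost $\ell$.

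Given $H=\hat O(A)$, put
$$q=\frac H{U-c},\qquad Y=\mathcal G\bar q=\hat O(\ell A\log^2M),\qquad\psi_\perp=\mathcal A(q+\mathcal QY)=\hat O(b\ell A\log^4M).$$
Up to a negligible error, $Y+\psi_\perp$ solves (4.5) with $H-H'$ in place of $H$, where
$$H'=(h+c)\psi_\perp-(U-c)\big[(\Lambda-1)Y-\overline{\mathcal QY}-\mathcal MY\big].$$
By (4.8),
$$H'=\hat O\big((b^2+M^{-1})\ell A\log^4M\big)=\hat O(M^{-1/6}A).$$
Repeating the construction with $H'$ finitely many times and summing, we solve (4.5) with $\psi=\hat O(\ell A\log^2M)$.

Every operator used is independent of $\omega$, or is multiplication by $\omega$ or by $(U-c)^{-1}$. All of them preserve vanishing for $s\le s_0$. Together with (4.6) and Step 2, this proves (i).

**Step 5: the pulses.** Fix $g\in C_c^\infty((1,2))$ with integral $1$, and let
$$Y=Y_0(X)\,T\hat g(T\omega)=\hat O(T).$$
Since $\mathcal MY=0$, the function $Y+\mathcal A\mathcal QY$ solves (4.5) with a source of size $\hat O(T/M)$. We remove this source by Step 4. The result is a solution with $H=0$ of the form
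$$\psi=Y+\hat O(TM^{-1/6}).$$
Define $w_i^\circ$ by (4.6). Then $w_i^\circ=O(T\log M)$, and
$$\Big|w_i^\circ-iK\Theta'Y_0\int_0^se^{-iKU(s-s')}g(s'/T)\,ds'\Big|\lesssim|\Theta'|\,TM^{-1/6}\log M .$$

On the set in (4.4), the integral has modulus $(1+o(1))T$. There we also have $|y|\lesssim b\ell/M$, so
$$|\Theta'|=|U+h|=(1+o(1))\frac{b_*}{b\,\ell},\qquad Y_0=(1+o(1))e^{-b_*/(2b|p|)} .$$
This proves (4.4). ∎

## 5. Emission of a new layer

Let $\tau_1=T_1/(a\lambda_2)$. In this section we solve the first-stage system on $[0,2\tau_1]$.

On each patch, $a_*\lambda_*^2/(a\lambda_2^2)\in[1,8]$. We may therefore choose $k$ in our finite set so that
$$k\,a_*\lambda_*^2\,\tau\in[1.2\lambda_3,1.8\lambda_3].\tag{5.1}$$
Put
$$\zeta=\frac{k\lambda_*}{M'}\mathbf n^\perp,\qquad s=a_*\lambda_*t,\qquad S'(0)=0.$$

### 5.1. Representation of the unknowns

We regard $\vartheta_2$ as a $0$-mode. Initially this is done by replacing $e^{i\langle\nu\rangle_M\varphi_2}$ with $e^{i(\nu_1+2\nu_2)y+i\nu_2X/M}$. On each patch we translate $(y,X)$ as in (3.1). We seek
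$$\vartheta_3=a_*\sum_{\nu\ne0}w_\nu,$$
a finite sum of modes.

We replace $\partial_2$ by $M\partial$, and the mean in $\varphi_2$ by the mean in $(y,X)$. Restriction to the physical line $X-y=\text{const}$ recovers the original equations up to negligible errors. Indeed, by Lemma 4.2(c), the nonconstant components of a $0$-mode on which $D$ vanishes are negligible.

The symbol $O$ now includes both the normalized $z$-derivatives and the operators (4.2). At a point $z$ of a patch we use the operators of that patch. Elsewhere we use those with $b_*=0$ and $s=a\lambda_2t$. No compatibility between these choices is needed: the operations on $\vartheta_2,\vartheta_3$ are local in $z$, and the lower profiles do not depend on $(y,X)$.

To define $|\mathbf D|^\kappa\vartheta_3$, we apply Lemma 3.1 to each Fourier component in $(\varphi_2,\varphi_3)$, with $\Xi=\lambda_1m'$. By (3.1) and Lemma 3.3(a), the phase gradient at $D=\eta$ is
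$$\eta M\xi_2+\langle\nu\rangle_{M'}\xi_3=\lambda_*(\eta\mathbf n+K\mathbf n^\perp)$$
up to a relative error $O(\varepsilon)$. Each subsequent term of the expansion gains a factor $O_*(R^{-1})$. By Lemma 4.2, for $v=O(\varepsilon)$,
$$|\mathbf D|^{-1}w_\nu=\lambda_*^{-1}\big(\Lambda^{-1}+O(\varepsilon M^C)\big)w_\nu,\qquad\partial\psi_2=\frac{a_*}{\lambda_*}\big(U+O(\varepsilon M^C)\big).$$
In the first formula, the error denotes a linear operator with the indicated cost. The hypotheses of Lemma 3.3 hold, and
$$\xi_2\wedge\xi_3=\frac{k\lambda_*^2}{MM'}(1+O(\varepsilon)).$$

### 5.2. The iteration

Substituting these formulas into (3.5), we obtain
$$\mathcal L_\nu w_\nu=\mathcal N_\nu .$$
Here $\mathcal N_\nu$ is the sum of a term linear in $w_\nu$, with cost $\varepsilon M^C$, and terms quadratic in $w$, with cost $M^C$. The equations for the lower profiles contain only slow terms and terms quadratic in $w$, because linear terms have zero mean in $\varphi_3$. The phase equations are slow.

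Multiply all right-hand sides by a time cutoff that equals $1$ on $[0,2\tau_1]$ and vanishes for $t\ge3\tau_1$. Let $\mathcal R$ be $\mathcal R_\nu$ on $w_\nu$ and integration in time on the other unknowns. Then $\mathcal R\mathcal N$ has Lipschitz constant $O(\varepsilon M^C)$.

Let $\chi(z)$ be supported in the concentric half patch and equal to $1$ on the quarter patch. Put $a'=\varepsilon^2a$ and $b'=M'^{-3/5}$. The only nonzero components of $v^\circ$ are
$$w_{\mathbf e_i}=\epsilon_i\chi w_i^\circ$$
and their conjugates, where
$$2a_*\epsilon_1c_1T/\ell=\tfrac32a',\qquad2a_*\epsilon_2c_2T/\ell=\tfrac32a'b'.\tag{5.2}$$
Thus $v^\circ=O(\varepsilon^2M)$, and (3.6) applies.

The structure of $\mathcal N$ gives, by induction on the iterate,
$$w_{\mathbf e_i}=\epsilon_i\chi w_i^\circ+O(\varepsilon^3M^C).\tag{5.3}$$
It also shows that all components of $v$ other than $w_{\pm\mathbf e_i}$ are $O(\varepsilon^4M^C)$. Each iteration at most doubles the largest $|\nu|$ that occurs, so this number is bounded in terms of $N$.

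### 5.3. The layer is sheared at time $\tau_1$

At $t=\tau_1$ we have $s\in[T_1,4T_1]$. Where $|U|\ge\frac13$,
$$iKs=(\beta_0\partial+iKs)-\beta_0\beta_1\partial .$$
So all powers of $Ks/T$ can be applied to $w_\nu$ there at no cost. Since $|K|s/T\gtrsim M^5$, the function $w_\nu$ is negligible in this region.

Where $|U|\le\frac34$,
$$\partial(e^{iKUs}w_\nu)=e^{iKUs}U'(\beta_0\partial+iKs)w_\nu .$$
Restrict to the physical line and define
$$W_\nu=\tilde\chi(U)\,e^{iKUs}e^{iP_\nu M\varphi_2}w_\nu,\qquad S''=-\frac k{M'}Us,\tag{5.4}$$
where $\tilde\chi=1$ for $|U|\le\frac13$ and $\tilde\chi=0$ for $|U|\ge\frac12$. Each derivative $\partial_2$ of $W_\nu$ costs at most $MT$. The same holds for $\vartheta_2$, by the third and fourth operators in (4.2).

With the phase $\Phi_3=\zeta\cdot x+S'+S''$, the profile
$$\vartheta_3=a_*\sum_\nu W_\nu e^{i\langle\nu\rangle_{M'}\varphi_3}\tag{5.5}$$
has the same realization as before, up to a negligible error. We also discard the negligible mean of the restriction of $\vartheta_2$.

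## 6. Shearing of the layer: proof of Proposition 2.2

### 6.1. The second stage

We now solve (3.2) on $[\tau_1,2\tau]$, with the data obtained in Section 5.3. The symbol $O$ now includes the normalized $z$-derivatives, $(MT)^{-1}\partial_2$ and $t\partial_t$.

The profile $\vartheta_3$ keeps the form (5.5), and its support lies over the half patch and in $\{|U|\le\frac12\}$. The phase $\Phi_3$ is defined over the patch and in $\{|U|<0.6\}$, where $0.7\le|U'|\le1.1$. Write
$$S''=-\frac k{M'}\,s\,(U+\varepsilon^{-1/2}\rho),\qquad\rho(\tau_1)=0,$$
and add $\rho$ to the unknowns $v$.

For $v=O(\varepsilon)$, formula (3.1) gives
$$u_2\cdot\zeta=\frac{k a_*\lambda_*}{M'}\big(U+O(\varepsilon M^C)\big).$$
The last two terms of (3.4) are $O_*(R^{-1/2}\lambda_2)$. Hence (3.4) takes the form
$$\partial_s(s\rho)=O(\varepsilon^{3/2}M^C),$$
and its right-hand side has Lipschitz constant $O(\varepsilon^{1/2}M^C)$. By Lemma 3.3(a),
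$$M'\xi_3=-k\lambda_*s\big(U'\mathbf n+O(s^{-1}+\varepsilon^{1/2}M^C)\big).\tag{6.1}$$

We can therefore apply Lemma 3.1 to $\vartheta_3$ with $\Xi=\lambda_2T$. Its small parameter is $T/(|K|s)\lesssim M^{-5}$. The $\nu$-coefficient of $\psi_3$ is
$$\frac{a_*}{|K||U'|\lambda_*s}\big(1+O(M^{-5})\big)W_\nu ,$$
where the error again denotes a linear operator. In particular, the hypotheses of Lemma 3.3 hold. By (3.5), the equation for $W_\nu$ is
$$s\partial_sW_\nu-i\operatorname{sgn}(K)\frac{\Theta'}{|U'|}W_\nu=\mathcal N_\nu .\tag{6.2}$$
Here $\mathcal N_\nu$ is the sum of a term linear in $W_\nu$, with cost $M^{-5}$, and quadratic terms with cost $M^C$. The coefficients depend on the other unknowns with Lipschitz constant at most $\varepsilon^{-1/2}M^C$, and they multiply $W=O(\varepsilon)$. The equations for the lower profiles consist of slow terms and quadratic terms of size $M^CW^2/s$.

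The propagator of the left-hand side of (6.2) is multiplication by
$$\exp\Big(i\operatorname{sgn}(K)\frac{\Theta'}{|U'|}\log\frac s{s'}\Big).$$
It has modulus one, and it is $O(1)$ in our class because $\log s\lesssim\log M\ll T$.

Let $\mathcal R$ be Duhamel's formula for $W$ and integration in time for the other unknowns. Let $v^\circ$ be the homogeneous solution with the data at $\tau_1$. The Lipschitz constant of $\mathcal R\mathcal N$ is $O(M^{-5}\log M)$, so (3.6) applies.

By induction on the iterate, using (5.3), we obtain $v=O(\varepsilon)$ and
$$W_\nu=O(\varepsilon^2M),\qquad\big||W_{\mathbf e_i}(t)|-|W_{\mathbf e_i}(\tau_1)|\big|\lesssim\varepsilon^2M^{-3},\qquad W_\nu=O(\varepsilon^4M^C)\ \ (\nu\ne\pm\mathbf e_i).\tag{6.3}$$
The degree is again bounded by a number $d(N)$.

By Lemma 3.2, the realizations of both stages have negligible residuals. Each of their space or time derivatives costs at most $O_*(\lambda_3)\ll\lambda_0^2$. They differ negligibly at $\tau_1$, so we may join them by Lemma 3.4 on $[\tau_1,\tau_1+\lambda_0^{-2}]$. This proves (1) and the assertions about $\theta(0)$ in (2).

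### 6.2. The new state

At time $\tau$, substitute $\varphi_1=\Phi_1(x)$ everywhere and rename $(\varphi_2,\varphi_3)$ as $(\varphi_1,\varphi_2)$. Thus
$$\vartheta_0^{\rm new}=\vartheta_0+\vartheta_1,\qquad\vartheta_1^{\rm new}=\vartheta_2,\qquad A_\nu^{\rm new}=2a_*W_\nu,\qquad\Phi_j^{\rm new}=\Phi_{j+1}.$$
The new amplitude is $a'=\varepsilon^2a\ge1/m'$. The new sets $\Sigma_1$ and $\Sigma_2$ are the pullbacks of $\Sigma_2$ and of the half patches times $\{|U|\le\frac12\}$. The realization is unchanged.

After the substitution, an $x$-derivative costs $O(\lambda_1\hat m)$ and an angular derivative costs $O(MT)$. Each derivative in the new norm therefore gains a factor $\varepsilon$. This absorbs all implicit constants up to order $J'$. It also shows that the phases are defined on the required neighbourhoods.

*Conditions (S1) and (S2).* These follow from $\vartheta_0+\vartheta_1=O(m)$, $\vartheta_2=O(M^2)$ and $A_\nu^{\rm new}=O(Ma')$.

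*Condition (S3).* The bounds on $\xi_1^{\rm new}=\xi_2$ follow from the old (S3) and Lemma 3.3(a). By (5.1) and (6.1),
$$M'|\xi_2^{\rm new}|\in(1+o(1))\,|U'|\,[1.2\lambda_3,1.8\lambda_3],\tag{6.4}$$
which gives the bounds on $\xi_2^{\rm new}$. Also $\partial_2\Phi_3=O(\lambda_3/\lambda_2)$, as required.

Finally, $u_0+u_1=O(m'^2)$, so (3.3) gives $S'+S''=O(m'^3\lambda_3/\lambda_2)$. Since $\lambda_1\lambda_3/\lambda_2^2\le R^{2\delta}$,
$$\nabla_x\Phi_2^{\rm new}=\zeta+O(m'^4\lambda_1\lambda_3/\lambda_2)=O(\lambda_2R^{6\delta}).$$

*Condition (S4).* The physical line contains a zero of $U$ with $|y|\le\frac12$ modulo $2\pi$ and $X\in[\ell+1,\ell+19]$. Let $I'$ be the interval in $\varphi_2$ of length $1/m'$ centred at this zero. It lies in the set (4.4), and $|U'|=1+o(1)$ on it.

Over the quarter patch and $I'$, formulas (4.4), (5.2), (5.3) and (6.3) give
$$|A_{\mathbf e_1}^{\rm new}|=(\tfrac32+o(1))a',\qquad|A_{\mathbf e_2}^{\rm new}|=(\tfrac32+o(1))a'b'.$$
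The other coefficients are $O(\varepsilon^{1.9}a')$, hence at most $M'^{-C_*}a'$. Together with (6.4), this is (S4).

*The new squares.* The gradient $\xi_1$ is nearly constant on the square of a patch, with $\frac12\lambda_1M^{-3}\le|\xi_1|\le3\lambda_1$. The set of $x$ for which $(x,\Phi_1(x))$ lies in the quarter patch is therefore a union of nearly straight strips. These have width $\gtrsim1/(\lambda_1\hat m)$ and total area $\gtrsim(\lambda_0\hat m)^{-2}\hat m^{-1}$.

They contain at least $\lceil R^2/m'\rceil$ grid squares of side $1/(\lambda_1m')$. Select exactly that many, and attach $I'$ to each. This proves (3) and completes the proof of Proposition 2.2. ∎

## 7. Mass distribution argument: proof of Theorem 1.1

**Step 1: parameters and first state.** Let $\mu_{n+1}=\mu_n^{1+\delta}$. Choose integers $N_n\to\infty$ with $N_n\le N_{n+1}\le N_n+1$, and put
$$M_n=\lceil\mu_n^{1/N_n}\rceil,\qquad m_0=M_0,\qquad m_{n+1}=m_nM_n^{4C_*}.$$
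Take $N_0$ large and then $\mu_0$ large. Let $N_n$ grow so slowly that $M_n\ge d(N_n)$ and that $M_n$ exceeds the threshold of Proposition 2.2 for $N=N_n$, $d\le d(N_n)$ and $J'=J(N_n+1)$.

Since $\log\mu_n$ grows geometrically, (2.1) holds with $(\lambda_0,M,M',m)=(\mu_n,M_n,M_{n+1},m_n)$. For the same reason,
$$\prod_{j\le n+1}m_j=\mu_n^{o(1)}.\tag{7.1}$$

For the first state take $a=1$, $\vartheta_0=\vartheta_1=0$, $\Sigma_1=[-1,1]^2$, $\Sigma_2=\Sigma_1\times[-1,1]$, and
$$\Phi_1=\lambda_1x_1,\qquad\Phi_2=\frac{\lambda_2}{M\lambda_1}\varphi_1,\qquad A_{\mathbf e_1}=\chi,\qquad A_{\mathbf e_2}=b\chi .$$
Here $\chi$ is a fixed cutoff supported in $\Sigma_2$ and equal to $1$ near a single box at the origin.

**Step 2: the solution and the force.** Apply Proposition 2.2 repeatedly. Let $t_0=0$, and let $t_{n+1}-t_n$ be the time $\tau$ of step $n$. Then
$$\mu_n^{-2}\le t_{n+1}-t_n\le4m_n\mu_{n+2}^{-(1-\delta)},$$
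so $t_n$ increases to a finite limit $t_\infty$.

For $n\ge1$, join consecutive pieces on $[t_n,t_n+\mu_n^{-2}]$ by Lemma 3.4. We obtain $\theta\in C^\infty([0,t_\infty);H^\infty)$ with $\theta(0)\in C_c^\infty$. For $n\ge1$, $\theta(t_n)$ is the realization of the $n$th state.

Set $f=\mathcal E(\theta)$. On $[t_n,t_{n+1}]$,
$$\|f\|_2\le C\mu_n^{3-N_n/2},\qquad\|\partial^\gamma_{x,t}f\|_2\le C_\gamma\mu_n^{C(1+|\gamma|)}\quad(|\gamma|\le N_n-4).$$
Interpolating between $L^2$ and $H^{2k}$ on this slab gives, for $N_n\ge2k+4$,
$$\|f\|_{H^k(\mathbb R^2\times(t_n,t_{n+1}))}\le C_k\,\mu_n^{C(k+1)-N_n/4}.$$
Hence every derivative of $f$ tends to zero as $t\to t_\infty$, and extension by zero gives a smooth force. For any prescribed $k$, its $H^k$ norm is as small as we wish if $N_0$ and $\mu_0$ are large.

**Step 3: the dimension.** Let $E$ be the intersection over $n$ of the unions of the squares of the $n$th state. By Proposition 2.2(3) and (7.1), generation $n$ has $\mu_n^{2-o(1)}$ squares, each of side
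$$r_n=(\mu_nm_n)^{-1}=\mu_n^{-1-o(1)}.$$
Dividing mass equally among children defines a probability measure on $E$.

If $r_{n+1}\le r<r_n$, a ball of radius $r$ meets at most $C(r/r_{n+1})^2$ squares of generation $n+1$. Its mass is thus at most
$$Cr^2\mu_{n+1}^{o(1)}=r^{2-o(1)}.$$
The mass distribution principle [Fa, Ch. 4] gives $\dim_{\mathcal H}E=2$.

**Step 4: blow-up.** Let $B$ be an open ball meeting $E$. It contains a square of some generation, and hence $\mu_n^{2-o(1)}$ squares of generation $n$.

Consider one of these squares at time $t_n$, in the notation of Definition 2.1. Shrink its box concentrically by the factor $M^{-4}$. On the smaller box, $\xi_1$, $\xi_2$ and $A_{\mathbf e_1}$ are nearly constant. Where $(x,\Phi_1(x))$ lies in it, (S1)–(S4) give
$$\nabla\theta=-M\xi_2|A_{\mathbf e_1}|\sin(M\varphi_2+\arg A_{\mathbf e_1})+o(a\lambda_2).$$
These points $x$ form strips much wider than $1/\lambda_2$. Therefore $|\nabla\theta|\ge a\lambda_2/4$ on a fraction $\gtrsim m^{-1}M^{-12}$ of the square.

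Summing over the squares and using (7.1), together with (S1)–(S3) for the upper bound, we find
$$\|\theta(t_n)\|_{H^1(B)}\ge\mu_{n+2}^{1-o(1)},\qquad\|\theta(t_n)\|_{H^2(B)}\le\mu_{n+2}^{2+o(1)}.$$
For $0<\sigma<1$, the interpolation inequality
$$\|\theta\|_{H^1(B)}^{2-\sigma}\le C\|\theta\|_{H^\sigma(B)}\|\theta\|_{H^2(B)}^{1-\sigma}$$
now yields
$$\|\theta(t_n)\|_{H^\sigma(B)}\ge\mu_{n+2}^{\sigma-o(1)}\longrightarrow\infty .$$
The case $\sigma\ge1$ follows. ∎
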